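\documentclass[10pt]{amsart}

\usepackage{amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem*{mthm}{Main Theorem}
\newtheorem*{app}{Application}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\name}[1]{\textsc{#1\/}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\KK}{{\mathbb K}}
\renewcommand{\AA}{{\mathbb A}}
\newcommand{\GGG}{\mathcal G}
\newcommand{\EEE}{\mathcal E}
\newcommand{\HHH}{\mathcal H}
\newcommand{\JJJ}{\mathcal J}
\newcommand{\OOO}{\mathcal O}
\newcommand{\SG}{S{\mathcal G}}
\newcommand{\tG}{\widetilde{\mathcal G}}
\newcommand{\lieg}{\mathfrak g}
\newcommand{\lieh}{\mathfrak h}
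\newcommand{\liea}{\mathfrak a}
\newcommand{\liesl}{\mathfrak{sl}}
\newcommand{\e}{\mathbf e}
\newcommand{\f}{\mathbf f}
\newcommand{\g}{\mathbf g}
\newcommand{\h}{\mathbf h}
\newcommand{\bt}{\mathbf t}
\newcommand{\bu}{\mathbf u}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\VEC}{Vec}
\DeclareMathOperator{\Spec}{Spec}

\title[Superrigidity in the Affine Cremona Group]
{Superrigidity of the Tame Subgroup of the Affine Cremona Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n \geq 3$. We determine all abstract actions of the group of tame automorphisms of $\AA^n$ with rational coefficients and Jacobian one on complex affine varieties of arbitrary dimension. They are exactly the restrictions of the algebraic actions of one ind-group, an extension of the special affine Cremona group by the closed $2$-forms. In particular, every such action extends canonically to the non-tame automorphisms of Jacobian one, and it is dominated by an action on jets at finitely many points of $\AA^n$. Up to a commuting action in which the elementary automorphisms have finite order, the same holds over the integers and for certain finitely generated subgroups. As an application we show that in dimension less than $2n$ only the obvious actions on products $\AA^n \times Z$ occur.
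\end{abstract}

\maketitle

\setcounter{subsection}{-1}

\subsection{Introduction}

We fix an integer $n \geq 3$. Let $\GGG_n = \Aut(\AA^n)$ be the complex affine Cremona group. We write $J\g$ for the Jacobian matrix of $\g \in \GGG_n$, and $\SG_n$ for the subgroup defined by $\det J\g = 1$. An automorphism
\[
	\e_i(p) := (x_1, \ldots, x_i + p, \ldots, x_n) \, ,
\]
where the polynomial $p$ does not involve $x_i$, is called \emph{elementary}, and so is the vector field $p \partial_i$. For a subring $k \subseteq \CC$, let $\EEE_n(k)$ be the group generated by the elementary automorphisms with coefficients in $k$. If $k$ is a field, this is the group of tame automorphisms over $k$ of Jacobian one. The letter $X$ always stands for an irreducible complex affine variety. We regard $\Aut(X)$ as an ind-group, so that homomorphisms of ind-groups into $\Aut(X)$ are the same as algebraic actions on $X$ (see \cite{FK}).

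Our starting point is the following result of \name{Kraft} and \name{Stampfli} \cite{KS}, which extends a theorem of \name{D\'eserti} for the plane \cite{De}.

\begin{thm}
	\label{KS.thm}
	On the tame subgroup, every abstract automorphism of $\GGG_n$ agrees with the composition of an inner automorphism and a field automorphism.
\end{thm}

\name{Stampfli} \cite{St} then gave a criterion for an abstract automorphism to be algebraic on a unipotent subgroup, and deduced that for $n = 3$ the agreement extends to the non-tame \name{Nagata} automorphism. \name{Belov-Kanel} and \name{Yu} \cite{BY} and \name{Kraft} \cite{Kr} studied homomorphisms that are assumed to be algebraic. \name{Cantat}, \name{Regeta} and \name{Xie} \cite{CRX} proved that $X \simeq \AA^n$ as soon as $\Aut(X)$ is abstractly isomorphic to $\GGG_n$. For countable groups, \name{Cantat} and \name{Xie} \cite{CX} showed that $\SL_n(\ZZ)$ cannot act faithfully on a variety of dimension less than $n-1$.

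Behind these results lies the question of how far an abstract homomorphism is forced to be algebraic. Each of them assumes that the homomorphism is bijective, or algebraic, or that $\dim X$ is small. For linear groups, the superrigidity theorems of \name{Bass--Milnor--Serre} and \name{Margulis} need no assumption of this kind. We prove such a theorem for polynomial automorphisms. Three definitions are needed to state it.

\begin{defn}
	A subgroup $\Gamma \subseteq \EEE_n(\QQ)$ is \emph{full} if it contains a positive power of every elementary automorphism with rational coefficients.
\end{defn}

Examples are $\EEE_n(\QQ)$, $\EEE_n(\ZZ)$, the finitely generated group $\langle \SL_n(\ZZ) \ltimes \ZZ^n, \e_1(x_2^2) \rangle$ (see Lemma~\ref{full.lem}), and their subgroups of finite index.

The ind-group that governs the actions of these groups is larger than $\SG_n$. For polynomial matrices $M$, $M'$ of determinant one, put
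\[
	W(M) := \tfrac{1}{3} \tr\bigl( (M^{-1} dM)^3 \bigr) \, , \qquad
	\beta(M, M') := \tr( M^{-1} dM \wedge dM' \, M'^{-1} ) \, .
\]
Expanding $d(MM')$ gives the \name{Polyakov--Wiegmann} identities
\begin{equation}
	\label{PW.eq}
	\begin{gathered}
	W(MM') = W(M) + W(M') - d\beta(M, M') \, , \\
	\beta(M, M') + \beta(MM', M'') = \beta(M, M'M'') + \beta(M', M'') \, .
	\end{gathered}
\end{equation}

\begin{defn}
	Let $\tG_n$ be the ind-group of all pairs $(\g, \omega)$, where $\g \in \SG_n$ and $\omega$ is a polynomial $2$-form with $d\omega = W(J\g)$. The product is
	\begin{equation}
		\label{prod.eq}
		(\g, \omega) \cdot (\h, \eta) :=
		\bigl( \g \circ \h, \ \h^\ast \omega + \eta - \beta(\h^\ast J\g, J\h) \bigr) \, .
	\end{equation}
\end{defn}

This is an extension of $\SG_n$ by the closed $2$-forms. Its formal analogue occurs in the work of \name{Gorbounov}, \name{Malikov} and \name{Schechtman} on chiral differential operators \cite{GMS}. As an extension of abstract groups it has a canonical splitting $s \colon \SG_n \to \tG_n$, with $s(\e) = (\e, 0)$ for elementary $\e$ (see Lemma~\ref{split.lem}).

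\begin{defn}
	Give $x_i$ and $dx_i$ weight $1$. For $N \geq 1$, the \emph{jet space} $\JJJ_N$ is the affine variety of all pairs $(\h, \eta)$, where $\h$ is an endomorphism of $\AA^n$ modulo terms of degree $> N+1$ and $\eta$ is a $2$-form modulo terms of weight $> N$, such that $\det J\h = 1$ and $d\eta = W(J\h)$ modulo terms of weight $> N$. Formula \eqref{prod.eq} defines an algebraic action of $\tG_n$ on $\JJJ_N$.
\end{defn}

\begin{mthm}
	Let $\Gamma \subseteq \EEE_n(\QQ)$ be a full subgroup, let $X$ be an irreducible affine variety of any dimension, and let $\theta \colon \Gamma \to \Aut(X)$ be an abstract homomorphism.
	\begin{enumerate}
	\item[(a)] There is a unique homomorphism of ind-groups $\Theta \colon \tG_n \to \Aut(X)$ such that $\theta$ and $\Theta \circ s$ agree on a full subgroup. We have
	\[
		\theta(\g) = \Theta(s(\g)) \circ \kappa(\g) \quad \textrm{for all $\g \in \Gamma$} \, ,
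	\]
	where $\kappa \colon \Gamma \to \Aut(X)$ is a homomorphism whose kernel is full and whose image commutes with the image of $\Theta$.
	\item[(b)] If $\Gamma = \EEE_n(\QQ)$, then $\kappa$ is trivial. Hence the abstract actions of $\EEE_n(\QQ)$ on $X$ correspond bijectively to the algebraic actions of $\tG_n$, and $\Theta \circ s$ extends $\theta$ to a homomorphism $\SG_n \to \Aut(X)$ which is a morphism on every algebraic subgroup.
	\item[(c)] There are integers $r, N \geq 1$, an irreducible affine variety $Z$ with trivial action, and a dominant $\tG_n$-equivariant morphism $(\JJJ_N)^r \times Z \to X$.
	\end{enumerate}
\end{mthm}

Thus the irreducible affine $\EEE_n(\QQ)$-varieties are precisely the spectra of the finitely generated $\tG_n$-stable subalgebras of the algebras $\OOO((\JJJ_N)^r \times Z)$.

\begin{rem}
	The theorem is false with $\SG_n$ in place of $\tG_n$. Indeed, the closed $2$-forms act non-trivially on $\JJJ_2$. By the uniqueness in (a), the action of $\EEE_n(\QQ)$ on $\JJJ_2$ does not extend to an algebraic action of $\SG_n$. In particular, $s$ is not a morphism of ind-groups.
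\end{rem}

In small dimension the jets disappear. Part (b) of the next statement shows that, for maps of Jacobian one, Theorem~\ref{KS.thm} requires no bijectivity.

\begin{app}
	\leavevmode
	\begin{enumerate}
	\item[(a)] In the Main Theorem, assume that $\dim X < 2n$ and that $\theta$ sends some elementary automorphism to an element of infinite order. Then there is an isomorphism $X \simeq \AA^n \times Z$ under which $\theta(\g) = \g \times \kappa'(\g)$, where $\kappa' \colon \Gamma \to \Aut(Z)$ has full kernel. In particular, if $\dim X \leq n$, then $\theta$ is the conjugation by an isomorphism $\AA^n \simeq X$.
	\item[(b)] Every non-trivial abstract homomorphism $\EEE_n(\CC) \to \GGG_n$ is of the form $\f \mapsto \g \circ \tau(\f) \circ \g^{-1}$, with $\g \in \GGG_n$ and a field embedding $\tau \colon \CC \to \CC$.
	\end{enumerate}
\end{app}

\begin{rem}
	The factor $\kappa$ is needed, because $\EEE_n(\ZZ)$ has non-trivial finite quotients. We do not know whether its image is always finite. Also, we do not claim that $\Theta \circ s$ is the only abstract extension of $\theta$ to $\SG_n$. So we do not decide the question, raised in \cite{St}, whether Theorem~\ref{KS.thm} holds on all of $\GGG_n$.
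\end{rem}

The proof has three steps. A degree estimate shows that powers of elementary automorphisms act unipotently. Their logarithms satisfy relations which turn out to present the Lie algebra of $\tG_n$. Finally, we integrate the action of this Lie algebra by comparing the generic orbit with a jet space. The last step is an algebraic counterpart of the classification of orbits of homeomorphism and diffeomorphism groups by \name{Chen} and \name{Mann} \cite{CM}.

\subsection{The extended group and its Lie algebra}

We begin with the splitting. We use that $K_i(A[x_1, \ldots, x_n]) = K_i(A)$ for $i = 1, 2$ and every regular noetherian ring $A$ (see \cite[V.6.3]{We}).

\begin{lem}
	\label{split.lem}
	The projection $\tG_n \to \SG_n$ has a section $s$ which is a homomorphism of groups, is a morphism on every algebraic subgroup, and satisfies $s(\e) = (\e, 0)$ for all elementary $\e$.
\end{lem}

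\begin{proof}
	Let $R = \CC[x_1, \ldots, x_n]$ and $\SL(R) = \bigcup_m \SL_m(R)$. By \eqref{PW.eq}, the pairs $(M, \omega)$ with $M \in \SL(R)$ and $d\omega = W(M)$ form a group under
	\[
		(M, \omega)(M', \omega') = (MM', \ \omega + \omega' - \beta(M, M')) \, .
	\]
	Both $W$ and $\beta$ vanish on the matrices that are unipotent triangular for a fixed ordering of the indices. Hence the pairs $(M, 0)$, with $M$ an elementary matrix, satisfy the Steinberg relations. The resulting homomorphism from the Steinberg group kills $K_2(R) = K_2(\CC)$, because $\beta$ vanishes if one argument is constant. As $K_1(R) = \CC^\ast$, the elementary matrices generate $\SL(R)$. So we obtain a homomorphism $M \mapsto (M, \omega(M))$ on $\SL(R)$.

	Writing $M$ as a product of elementary matrices, we see that $\omega(\h^\ast M) = \h^\ast \omega(M)$ for $\h \in \GGG_n$. Since $J(\g \circ \h) = \h^\ast J\g \cdot J\h$, the map $s(\g) := (\g, \omega(J\g))$ is a homomorphism. For elementary $\e$ the matrix $J\e$ is unipotent triangular for some ordering, so $\omega(J\e) = 0$.

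	The Jacobians of the elements of an algebraic subgroup $G$ form a matrix $M$ over $\OOO(G)[x_1, \ldots, x_n]$. The class of $M(0)^{-1}M$ in $K_1$ is trivial, so this matrix is a product of elementary ones. Therefore $\omega(J\g)$ depends regularly on $\g \in G$.
\end{proof}

Every element of $\tG_n$ is joined to the neutral element by a morphism $\AA^1 \to \tG_n$. This is clear for $(\g, 0)$ with $\g$ affine. If $\g(0) = 0$ and $J\g(0) = 1$, then for $(\g, \omega)$ we take the curve $t \mapsto (t^{-1}\g(tx), (tx)^\ast \omega)$. In particular, $\tG_n$ is connected.

Let $\lieg$ be the space of pairs $(\xi, \omega)$ of a divergence-free polynomial vector field and a closed polynomial $2$-form. We abbreviate $(\xi, 0)$ to $\xi$ and $(0, \omega)$ to $\omega$. Linearizing the equations of $\tG_n$ shows that $\Lie \tG_n \subseteq \lieg$. We choose the sign of the bracket so that an action on $X$ induces a homomorphism to the Lie algebra $\VEC(X)$ of vector fields. By \eqref{prod.eq}, left multiplication by $(\xi, \omega)$ is the vector field
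\begin{equation}
	\label{field.eq}
	(\h, \eta) \longmapsto
	\bigl( \xi \circ \h, \ \h^\ast \omega - \tr( \h^\ast dJ\xi \wedge dJ\h \, (J\h)^{-1} ) \bigr) \, .
\end{equation}
Evaluating the bracket of two such fields at $(\id, 0)$ gives
\begin{equation}
	\label{bracket.eq}
	[(\xi, \omega), (\xi', \omega')] =
	\bigl( [\xi, \xi'], \ L_\xi \omega' - L_{\xi'} \omega + 2 \tr(dJ\xi \wedge dJ\xi') \bigr) \, ,
\end{equation}
where $L_\xi$ is the Lie derivative.

Let $S_k$ be the space of divergence-free fields with homogeneous coefficients of degree $k$. Then $S_1 = \liesl_n$, and $S_k$ is a simple $\liesl_n$-module with highest weight vector $x_n^k \partial_1$. So $S_k$ is spanned by the fields $\lambda^k v$, where $\lambda$ is a linear form and $v$ is a constant field with $\lambda(v) = 0$. We collect these fields in the series $e^\lambda v$. Identities between such series are to be read separately in each degree in the linear forms. By \eqref{bracket.eq},
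\begin{equation}
	\label{exp.eq}
	[e^\lambda v, e^\mu w] =
	\bigl( e^{\lambda + \mu}(\mu(v) w - \lambda(w) v), \
	2 \lambda(w) \mu(v) \, de^\lambda \wedge de^\mu \bigr) \, .
\end{equation}
The subalgebra generated by the elementary fields contains $\liesl_n$, hence every $S_k$, hence by \eqref{exp.eq} every $df \wedge dg$. Thus \emph{the elementary fields generate $\lieg$}, and $\Lie \tG_n = \lieg$.

We now find the relations between these generators. Our model is the computation of the Steinberg Lie algebra by \name{Kassel} and \name{Loday} \cite{KL}. For presentations of Lie algebras of vector fields by other generators, see \cite{LP}.

\begin{prop}
	\label{pres.prop}
	Let $\liea$ be a complex Lie algebra, and let $D_i \colon \CC[x_j : j \neq i] \to \liea$, $1 \leq i \leq n$, be linear maps such that
	\begin{equation}
		\label{rel.eq}
		\begin{aligned}
		{[D_i(p), D_i(q)]} &= 0 \, , \\
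		[D_i(p), D_j(q)] &= D_j(p \, \partial_i q)
		\quad \textrm{if $i \neq j$ and $\partial_j p = 0$} \, .
		\end{aligned}
	\end{equation}
	Then there is a unique homomorphism $D \colon \lieg \to \liea$ with $D(p \partial_i) = D_i(p)$.
\end{prop}

\begin{proof}
	The $D_i(x_j)$ satisfy the Steinberg relations, which present $\liesl_n$ for $n \geq 3$ (see \cite{KL}). So $\liea$ is an $\liesl_n$-module. Let $\mathfrak s_l \simeq \liesl_{n-1}$ be the subalgebra that omits the index $l$. By \eqref{rel.eq}, both of the maps
	\[
		p \partial_l \mapsto D_l(p) \qquad \textrm{and} \qquad
		x_l^k \partial_i \mapsto D_i(x_l^k) \quad (i \neq l)
	\]
	are $\mathfrak s_l$-equivariant. The copy of $\liesl_2$ attached to a simple root lies in $\mathfrak s_1$ or in $\mathfrak s_n$. Hence $D_1(x_n^k)$ satisfies the defining relations of the highest weight vector of $S_k$, and we get an equivariant map $D \colon S_k \to \liea$ with $D(x_n^k \partial_1) = D_1(x_n^k)$. The same equivariance properties give $D(p\partial_i) = D_i(p)$ successively for the fields $x_n^k \partial_i$ with $i < n$, for all $p\partial_i$ with $i < n$, for $x_1^k \partial_n$, and for all $p \partial_n$.

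	Put $E(\lambda, v) := D(e^\lambda v)$ and consider the defect
	\[
		[E(\lambda, v), E(\mu, w)] - E(\lambda + \mu, \ \mu(v) w - \lambda(w) v) \, .
	\]
	In each degree, it is an $\SL_n$-equivariant polynomial map to a finite-dimensional submodule of $\liea$. It vanishes if $\lambda(w) = 0$. Indeed, using $\SL_n$ we may assume that $(v, w) = (\partial_1, \partial_2)$ or that $v$, $w$ are multiples of $\partial_1$, and then \eqref{rel.eq} applies. By symmetry it vanishes if $\mu(v) = 0$. As it is bilinear in $v$ and $w$, we get
	\begin{equation}
		\label{defect.eq}
		[E(\lambda, v), E(\mu, w)] =
		E(\lambda + \mu, \ \mu(v) w - \lambda(w) v) + \lambda(w) \mu(v) \, \Phi(\lambda, \mu)
	\end{equation}
	for linearly independent $\lambda$, $\mu$, where $\Phi$ is skew-symmetric and regular in each degree. The dependent pairs have codimension $n - 1 \geq 2$, so $\Phi$ is polynomial in each degree. Thus $\Phi(\lambda, \mu) = b(e^\lambda, e^\mu)$ for a skew-symmetric bilinear map $b$ on $R = \CC[x_1, \ldots, x_n]$ with values in $\liea$.

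	Let $\lambda_1, \lambda_2, \lambda_3$ be independent, let $\lambda_i(v_i) = 0$, and put $a_{ij} := \lambda_j(v_i)$. The six numbers $a_{ij}$ with $i \neq j$ can be prescribed freely. We expand the Jacobi identity for the $E(\lambda_i, v_i)$ by \eqref{defect.eq}. The terms without $\Phi$ cancel by the Jacobi identity for vector fields. What remains says that the sum of
	\[
		(a_{12} + a_{13})(a_{23} a_{31} - a_{32} a_{21}) \, \Phi(\lambda_1, \lambda_2 + \lambda_3)
		+ a_{23} a_{32} \, [E(\lambda_1, v_1), \Phi(\lambda_2, \lambda_3)]
	\]
	over the cyclic permutations of the indices is zero.

	First take $a_{12} = a_{23} = a_{31} = 1$ and the other $a_{ij}$ equal to zero. This gives
	\[
		b(f, gh) + b(g, hf) + b(h, fg) = 0 \quad \textrm{for all $f, g, h \in R$} \, .
	\]
	The quotient of $\bigwedge^2 R$ by these relations is $\Omega^1_R / dR$, via $f \wedge g \mapsto f \, dg$ (see \cite[2.1.14]{Lo}), and $d$ identifies this space with the closed $2$-forms. So we can extend $D$ linearly to $\lieg$ by $D(2 \, df \wedge dg) := b(f, g)$. By \eqref{exp.eq} and \eqref{defect.eq}, $D$ preserves the bracket of any two vector fields.

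	Next take $a_{23} = a_{32} = 1$ and $a_{21} = a_{31} = 0$, with $v_1$ arbitrary. This gives
	\[
		[E(\lambda_1, v_1), \Phi(\lambda_2, \lambda_3)] =
		a_{12} \Phi(\lambda_1 + \lambda_2, \lambda_3) + a_{13} \Phi(\lambda_2, \lambda_1 + \lambda_3) \, ,
	\]
	that is, $[D\xi, b(f, g)] = b(\xi f, g) + b(f, \xi g)$. Hence $D[\xi, y] = [D\xi, Dy]$ for all vector fields $\xi \in \lieg$ and all $y \in \lieg$. The elements $\xi$ with this property form a subalgebra, which must be $\lieg$.
\end{proof}

In the rest of this section we extend scalars to an algebraically closed field $\KK \supseteq \CC$. For a finite set $F \subseteq \AA^n$, let $\lieg(F, N)$ consist of the elements of $\lieg$ whose Taylor expansion at every point of $F$ has only terms of weight $> N$. Here $\partial_i$ has weight $-1$. Contraction with the volume form identifies divergence-free fields with closed $(n-1)$-forms. We use two facts about polynomial forms, valid for $j \geq 1$.
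\begin{enumerate}
	\item[(I)] Given closed $j$-forms $\omega_a$ for $a \in F$, there is a closed $j$-form that agrees with $\omega_a$ to a prescribed order at each $a$. (Interpolate primitives of the $\omega_a$.)
	\item[(II)] A closed $(j+1)$-form that vanishes to order $m$ along $F$ has a primitive with the same property. (It has such a primitive for each single point of $F$. Correct any primitive by means of (I).)
\end{enumerate}
We call $\h(0)$ the \emph{base point} of $(\h, \eta) \in \JJJ_N$.

\begin{lem}
	\label{jet.lem}
	Let $Y \subseteq (\JJJ_N)^r$ be the open set where the $r$ base points are distinct. Then $(\JJJ_N)^r$ is smooth and irreducible, the complement of $Y$ has codimension at least $2$, and $Y$ is simply connected. If $y \in Y$ has the set of base points $F$, then $\lieg \to T_y Y$ is surjective with kernel $\lieg(F, N)$.
\end{lem}

\begin{proof}
	The jets with base point $0$ form an algebraic group $\JJJ_N^0$ under \eqref{prod.eq}. The filtration by weight shows that it is the semi-direct product of $\SL_n$ and a unipotent group. Hence $\JJJ_N \simeq \AA^n \times \JJJ_N^0$ is the product of $\SL_n$ and an affine space, and the first assertions follow.

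	Right multiplication by $(\JJJ_N^0)^r$ commutes with $\tG_n$, so we may assume that $y$ consists of the jets $(a + \id, 0)$, $a \in F$. A tangent vector at $y$ is then a tuple of truncated divergence-free fields and truncated closed $2$-forms. By \eqref{field.eq}, the map $\lieg \to T_y Y$ takes the truncated Taylor expansions along $F$. It is surjective by (I).
\end{proof}

For the Lie algebra of all vector fields, statements like the next one can be found in \cite{BB}.

\begin{prop}
	\label{codim.prop}
	Every subalgebra $\lieh \subseteq \lieg$ of finite codimension contains some $\lieg(F, N)$.
\end{prop}

\begin{proof}
	The kernel $\lieh'$ of the action of $\lieh$ on $\lieg / \lieh$ has finite codimension, and $[\lieh', \lieg] \subseteq \lieh$. Let $\lambda \neq 0$ be a linear form, and use $\SL_n$ to arrange that $\lambda = x_1$. There is a non-zero $p = p_\lambda \in \KK[\lambda]$ such that $p \partial_2$ and $p \, dx_1 \wedge dx_2$ lie in $\lieh'$. If $\xi$ is divergence-free and $\xi(x_1) = 0$, then \eqref{bracket.eq} gives
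	\[
		[p \partial_2, \xi] = (p \, \partial_2 \xi, \ 0) \, , \qquad
		[\xi, \ p \, dx_1 \wedge dx_2] = (0, \ -d( \xi(x_2) \, p \, dx_1 )) \, .
	\]
	In the first formula we can take for $\xi$ the field corresponding to $d(dx_1 \wedge \gamma)$, for any $(n-3)$-form $\gamma$. Then $p \, \partial_2 \xi$ corresponds to $d(p \, dx_1 \wedge \partial_2 \gamma)$, and $\partial_2 \gamma$ is arbitrary. In the second formula $\xi(x_2)$ is arbitrary, since $n \geq 3$. Thus, for $j = n-2$ (vector fields) and for $j = 1$ ($2$-forms), $\lieh$ contains $d\alpha$ for all $\alpha \in p_\lambda \, d\lambda \wedge \Omega^{j-1}$.

	Let $\lambda$ run through $2n - 1$ linear forms, any $n$ of which are independent. The set $F$ of points where at least $n$ of the $p_\lambda$ vanish is finite. At any other point, the $p_\lambda \, d\lambda$ span the cotangent space. So the submodule $\sum_\lambda p_\lambda \, d\lambda \wedge \Omega^{j-1}$ of $\Omega^j$ contains all $j$-forms that vanish to sufficiently high order along $F$. Now apply (II).
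\end{proof}

\subsection{Elementary automorphisms act unipotently}

Recall that $\g \in \Aut(X)$ is \emph{locally finite} if $\OOO(X)$ is a union of finite-dimensional $\g^\ast$-stable subspaces, and \emph{unipotent} if $\g^\ast$ is the exponential of a locally nilpotent derivation. The aim of this section is the following result.

\begin{prop}
	\label{unip.prop}
	Let $\Gamma$ be full and let $\theta \colon \Gamma \to \Aut(X)$ be a homomorphism. For every elementary $\e \in \Gamma$, some positive power of $\theta(\e)$ is unipotent.
\end{prop}

The proof rests on degree bounds whose exponents depend only on $d := \dim X$. We may assume $d \geq 1$. Let $\bar X$ be the normalization of a projective closure of $X$, and let $H$ be the pull-back of the hyperplane at infinity.

By a \emph{class} we mean the numerical class of a big and nef $\RR$-divisor on a smooth projective model of $X$, identified with its pull-backs to higher models. Intersection numbers of $d$ classes are positive and invariant under $\Aut(X)$. If $A$ is a class, and $B$, $C$ are products of $j$ and $k$ classes with $j + k \leq d$, then
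\begin{equation}
	\label{siu.eq}
	(A^d) \, (B \cdot C \cdot A^{d-j-k}) \leq c_0 \, (B \cdot A^{d-j}) \, (C \cdot A^{d-k}) \, ,
	\qquad c_0 := 2^{d^2} \, .
\end{equation}
This is a form of \name{Siu}'s inequality (cf. \cite{Da}), and we recall why it holds. Let $q$ be the intersection pairing against a product of $d-2$ classes. By the Hodge index theorem, $q$ is negative semi-definite on $A^\perp$. The Cauchy--Schwarz inequality on $A^\perp$ then gives $q(A, A) q(u, v) \leq 2 q(A, u) q(A, v)$ for classes $u$, $v$. Apply this to $u = B_a$, $v = C_b$ and the product $B_1 \cdots B_{a-1} C_1 \cdots C_{b-1} A^{d-a-b}$, and multiply over $a \leq j$ and $b \leq k$.

A \emph{polarization} is a finite or infinite formal sum $L = \sum L_i$ of classes with $0 < \sum (L_i \cdot H^{d-1}) < \infty$. By \eqref{siu.eq} with $A = H$, intersection numbers of polarizations converge. Passing to limits, \eqref{siu.eq} holds for polarizations. Write $L \preceq L'$ if $(L \cdot C) \leq (L' \cdot C)$ for all products $C$ of $d-1$ classes. For $\g \in \Aut(X)$, let $\|\g\|_L$ be the smallest number $\Lambda$ with $\g^\ast L \preceq \Lambda L$. It is at least $1$, it is submultiplicative in $\g$, and by \eqref{siu.eq}
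\begin{equation}
	\label{norm.eq}
	(\g^\ast L \cdot L^{d-1}) \leq \|\g\|_L \, (L^d) \leq c_0 \, (\g^\ast L \cdot L^{d-1}) \, .
\end{equation}
Any two polarizations satisfy $aL \preceq L' \preceq bL$ for some $a, b > 0$, and then $\|\g\|_L \leq (b/a) \|\g\|_{L'}$. We call $\g$ \emph{slow} if $\|\g^m\|_L^{1/|m|} \to 1$ for $m \to \pm\infty$. This does not depend on $L$.

\name{Hu} \cite{Hu} recently proved that subexponential degree growth is always polynomially bounded. We need a bound that is uniform in the polarization, and we prove it directly.

\begin{lem}
	\label{cyclic.lem}
	There is a constant $c$, depending only on $d$, such that
	\[
		\|\g^m\|_L \leq (2m \|\g\|_L)^c
	\]
	for all slow $\g$, all polarizations $L$ and all $m \geq 1$.
\end{lem}

\begin{proof}
	Put $L_k := (\g^k)^\ast L$. For $\sigma > 0$, the sum $P_\sigma := \sum_{k \geq 0} e^{-\sigma k} L_k$ is a polarization. Let $z(\sigma) := (P_\sigma^d)$. We define a symmetric probability measure on $\NN^d$ by giving $(k_1, \ldots, k_d)$ the mass
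	\[
		z(\sigma)^{-1} e^{-\sigma(k_1 + \ldots + k_d)} (L_{k_1} \cdots L_{k_d}) \, .
	\]
	The mean of $k_1 + \ldots + k_d$ is $\mu(\sigma) := -(\log z)'(\sigma)$, and its variance is $-\mu'(\sigma)$.

	For $t \in \NN$, the tail $A := e^{-\sigma t} (\g^t)^\ast P_\sigma$ satisfies $A \preceq P_\sigma$. So \eqref{siu.eq} with $C = P_\sigma^{d-j}$ gives $(B \cdot P_\sigma^{d-j}) / (P_\sigma^d) \leq c_0 (B \cdot A^{d-j}) / (A^d)$. Take $B = \prod_{i \leq j} e^{-\sigma(a_i + t)} L_{a_i + t}$ with $a_i \in \NN$. By the invariance of intersection numbers under $\g^t$, we get
	\begin{equation}
		\label{mono.eq}
		\Pr( k_i = a_i + t \textrm{ for } i \leq j ) \leq c_0 \Pr( k_i = a_i \textrm{ for } i \leq j ) \, .
	\end{equation}

	\emph{Claim: there is $\delta > 0$, depending only on $d$, such that for every symmetric probability measure on $\NN^d$ satisfying \eqref{mono.eq}, if $\sum k_i$ has finite mean $\mu \geq 1/\delta$, then it has variance at least $\delta \mu^2$.}

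	Otherwise there is a sequence of such measures for which $\mu \to \infty$ and the variance is $o(\mu^2)$. Rescale them by $1/\mu$. A subsequence converges weakly to a symmetric probability measure on the simplex $\{ y_i \geq 0, \ \sum y_i = 1 \}$. Let $j \geq 1$ be maximal such that $y_1, \ldots, y_j$ are all positive with positive probability. Let $\nu \neq 0$ be the restriction to $(0, \infty)^j$ of the law of $(y_1, \ldots, y_j)$. By maximality and symmetry, $\nu$ is supported on the hyperplane $y_1 + \ldots + y_j = 1$. In the limit, \eqref{mono.eq} yields
	\[
		\int \psi(y_1 - t, \ldots, y_j - t) \, d\nu \leq c_0 \int \psi \, d\nu
	\]
	for all $t > 0$ and all continuous $\psi \geq 0$ with compact support in $(0, \infty)^j$. Choose $a$ in the support of $\nu$, let $t < \min a_i$, and let $\psi$ be a small bump at $(a_1 - t, \ldots, a_j - t)$. Then the left side is positive and the right side is zero. This proves the claim.

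	The function $\mu$ is decreasing. If $\mu(\sigma) \geq 1/\delta$, the claim gives $(1/\mu)' \geq \delta$ on $(0, \sigma]$, and so $\mu(\sigma) \leq 1/(\delta \sigma)$. In all cases, $\mu(\sigma) \leq \delta^{-1}(1 + \sigma^{-1})$. We integrate this from $1/m$ to $\sigma_0 := 1 + \log \|\g\|_L$. Since $P_{\sigma_0} \preceq 2L$, we obtain
	\[
		e^{-1} (L_m \cdot L^{d-1}) \leq z(1/m) \leq
		(e^{\sigma_0} m \sigma_0)^{1/\delta} \, 2^d (L^d) \, .
	\]
	The lemma now follows from \eqref{norm.eq}.
\end{proof}

The point of the next lemma is that the exponent does not depend on the rank.

\begin{lem}
	\label{abelian.lem}
	There is a constant $c'$, depending only on $d$, with the following property. If $\ZZ^r \to \Aut(X)$, $a \mapsto \g_a$, is a homomorphism and all $\g_a$ are slow, then $\|\g_a\|_H = O(|a|^{c'})$ as $|a| := \sum |a_i| \to \infty$.
\end{lem}

\begin{proof}
	Put $b := 3c + 1$ and fix an integer $\Lambda \geq \max(3^r, 4b^2)$. Call a polarization $L$ \emph{$M$-good} if $\|\g_a\|_L \leq \Lambda$ whenever $|a| \leq M$. For $M_0 := r\Lambda$, the sum $L_0 := \sum_a \Lambda^{-|a|/M_0} \g_a^\ast H$ converges and is $M_0$-good.

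	Let $L$ be $M$-good, with $M \geq M_0$. For $a \neq 0$, put $q := \lceil |a| / (\Lambda M) \rceil$. Division with remainder gives $a = q \Lambda a' + a''$, where $|a'| \leq M$ and all $|a''_i| \leq q\Lambda$. So $a''$ is a sum of $q$ vectors of norm at most $M$. By Lemma~\ref{cyclic.lem},
	\[
		\|\g_a\|_L \leq (2\Lambda^2)^{cq} \Lambda^q \leq \Lambda^{bq} \leq \Lambda^b w^{-|a|} \, ,
		\qquad \textrm{where } w := \Lambda^{-b/(\Lambda M)} \, .
	\]
	Using this for $a$ and $-a$, we see that $L' := \sum_a w^{2|a|} \g_a^\ast L$ satisfies
	\[
		\Lambda^{-b} \Bigl( \sum_a w^{3|a|} \Bigr) L \preceq L' \preceq
		\Lambda^b \Bigl( \sum_a w^{|a|} \Bigr) L \, .
	\]
	The ratio of the two sums is $\bigl( (1 + w + w^2)/(1 - w + w^2) \bigr)^r \leq 3^r \leq \Lambda$. Hence $\| \cdot \|_L \leq \Lambda^{2b+1} \| \cdot \|_{L'}$. On the other hand $\|\g_a\|_{L'} \leq w^{-2|a|}$, so $L'$ is $\Lambda^{1/2} M$-good.

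	By iteration, $|a| \leq \Lambda^{k/2} M_0$ implies $\|\g_a\|_{L_0} \leq \Lambda^{(2b+1)k + 1}$. So we can take $c' = 4b + 2$.
\end{proof}

We combine this bound with a dimension count. The idea of getting local finiteness from linear relations between automorphisms is taken from \name{Urech} \cite{Ur}.

\begin{proof}[Proof of Proposition~\ref{unip.prop}]
	By symmetry, let $\e = \e_1(p)$ with $p \neq 0$. Choose a non-trivial translation $\bt = \e_2(m) \in \Gamma$. Conjugation by $\bt$ acts on the group of all $\e_1(q)$ by a shift $T$ of the variable $x_2$. The operator $\Delta := T - 1$ on $\QQ[x_2, \ldots, x_n]$ is surjective and locally nilpotent. Given $\ell \geq 1$, we may therefore replace $\e$ by a power and assume that $p = \Delta^\ell q$ with $\e_1(q) \in \Gamma$. The $\Delta^i q$ generate a $T$-stable free abelian group $A$ of finite rank, and $\langle \bt \rangle \ltimes \e_1(A)$ is a finitely generated nilpotent subgroup of $\Gamma$. Put $\bu_a := \theta(\e_1(a))$ for $a \in A$. We use this construction three times.

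	\emph{Step 1: $\theta(\e)$ is slow.} Take $\ell = 1$. Then $\e$ lies in the commutator subgroup of a finitely generated nilpotent group, so the word length of $\e^k$ is $o(|k|)$. Submultiplicativity shows that $\theta(\e)$ is slow. An automorphism with a slow power is slow, so this conclusion holds for every elementary automorphism in $\Gamma$.

	\emph{Step 2: $\theta(\e)$ is locally finite.} Take $\ell \geq 3c'd$. Suppose that the iterates of some $f \in \OOO(X)$ under $\bu_p$ span an infinite-dimensional space. Let $I$ be the annihilator of $f$ in the group algebra $\CC[A]$, and let $\zeta \in \CC[A]$ be the element corresponding to $p$. Then $I \cap \CC[\zeta] = 0$, so $I$ lies in a prime ideal modulo which $\zeta$ is transcendental. The residue field of this prime has a discrete valuation over $\CC$ that is non-zero on $\zeta$. It induces a homomorphism $v \colon A \to \ZZ$ with $v(p) \neq 0$. Elements $a \in A$ with distinct values $v(a)$ are linearly independent modulo the prime, so the corresponding functions $\bu_a^\ast f$ are linearly independent.

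	Let $h \geq \ell$ be maximal with $v(\Delta^h q) \neq 0$, and put $a_j := \Delta^{h-j} q$ for $0 \leq j \leq \ell$. Then $v(T^k a_j) = \sum_i \binom{k}{i} v(\Delta^i a_j)$ is a polynomial in $k$ of degree exactly $j$. Hence there is $\varepsilon > 0$ such that, for large $k$, the values of $v$ on the elements
	\[
		a = T^k (m_0 a_0 + \ldots + m_\ell a_\ell) \, , \qquad 0 \leq m_j \leq \varepsilon k \, ,
	\]
	are distinct. This gives at least $(\varepsilon k)^{\ell + 1}$ independent functions $\bu_a^\ast f$. By Step 1 and Lemma~\ref{abelian.lem}, applied to $A$ and to $\langle \bt \rangle$, these elements satisfy $\|\bu_a\|_H = O(k^{3c'})$.

	Now $f$ is a section of $m'H$ for some $m'$. For any $\g \in \Aut(X)$, the poles of $\g^\ast f$ on $\bar X$ lie in the support of $H$. Its polar divisor has $H$-degree at most $m'(\g^\ast H \cdot H^{d-1})$, and this number bounds the order of every pole. So our functions are sections of a multiple $O(k^{3c'})$ of $H$, and they span a space of dimension $O(k^{3c'd})$. This contradicts $\ell \geq 3c'd$. Again the conclusion holds for every elementary automorphism in $\Gamma$.

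	\emph{Step 3: a power of $\theta(\e)$ is unipotent.} Take $\ell = 1$. By Step 2, there is a finite-dimensional subspace that generates $\OOO(X)$ and is stable under $\theta(\bt)$ and all $\bu_a$. The finitely many characters of $A$ that occur in it are permuted by $T$, and so they are fixed by some $T^k$, $k \geq 1$. Thus $\bu_a$ is unipotent for all $a \in (T^k - 1)A$. This group has finite index in $\Delta A$, because $1 + T + \ldots + T^{k-1}$ is invertible on $A \otimes \QQ$. As $p \in \Delta A$, we are done.
\end{proof}

\subsection{Proof of the Main Theorem}

The intersection of two full subgroups is full. We also need the following.

\begin{lem}
	\label{full.lem}
	\leavevmode
	\begin{enumerate}
	\item[(i)] A subgroup of $\EEE_n(\QQ)$ is full if it contains positive powers of all $\e_i(1)$, of all $\e_i(x_j)$ and of $\e_1(x_2^2)$.
	\item[(ii)] If $\Gamma$ is full and $\g \in \EEE_n(\QQ)$, then $\g^{-1} \Gamma \g$ is full.
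	\end{enumerate}
\end{lem}

\begin{proof}
	Given a subgroup, let $P_i$ be the $\QQ$-vector space of all $p$ such that the subgroup contains a positive power of $\e_i(p)$. Let $p \in P_i$ and $q \in P_j$, with $i \neq j$ and $\partial_j p = 0$. By conjugation, $\exp(mp\partial_i) q \in P_j$ for infinitely many integers $m$. Hence $p \, \partial_i q \in P_j$.

	(i) By this rule, $P_j$ is stable under $\liesl_{n-1}(\QQ)$. Moreover, $x_l^k \in P_i$ implies $x_l^k \in P_j$ for $j \neq i, l$ (take $q = x_i$). So if one $P_i$ contains a non-zero form of degree $k$, then every $P_j$ contains all forms of degree $k$ that do not involve $x_j$. This is the case for $k \leq 2$. From $x_3^k \in P_2$ and $x_2 x_3 \in P_1$ we get $x_3^{k+1} \in P_1$, and we conclude by induction.

	(ii) The $\e_i(a x_j^k)$ with $a \in \QQ$ generate $\EEE_n(\QQ)$, because they generate a group containing $\SL_n(\QQ)$ and powers of linear forms span all polynomials. By symmetry, we may assume that $\g = \e_1(a x_2^k)$. Let $\e = \e_j(q)$, where $j \neq 2$ or $\partial_1 q = 0$. Then $\e^{-m} \g \e^m \g^{-1} = \e_l(q_m)$ for a fixed $l$, where $q_m$ depends polynomially on $m$ and $q_0 = 0$. So $\g \e^m \g^{-1} \in \Gamma$ for sufficiently divisible $m$, which means that $q \in P_j$ for the group $\g^{-1} \Gamma \g$. In particular $x_1 \in P_3$ and $x_3 \in P_2$, whence $x_1 \in P_2$. Now (i) applies.
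\end{proof}

\begin{proof}[Proof of the Main Theorem]
	\emph{Step 1: the action of $\lieg$.} By Proposition~\ref{unip.prop}, we can define
	\[
		D_i(p) := \tfrac{1}{m} \log \theta(\e_i(mp))^\ast \in \VEC(X)
	\]
	for rational $p$, where $m$ is sufficiently divisible. For fixed $i$, these are commuting locally nilpotent derivations that depend $\QQ$-linearly on $p$. We extend $D_i$ linearly to larger fields of scalars. Its values remain locally nilpotent. If $p$, $q$ are rational, $i \neq j$ and $\partial_j p = 0$, then conjugation in $\Gamma$ gives
	\[
		\exp(m D_i(p)) \, D_j(q) \, \exp(-m D_i(p)) = D_j( \exp(mp\partial_i) q )
	\]
	for all sufficiently divisible $m$. Both sides are polynomial in $m$, and their linear terms give \eqref{rel.eq}. So Proposition~\ref{pres.prop} yields a homomorphism $D \colon \lieg \to \VEC(X)$.

	\emph{Step 2: the generic orbit.} In this step we extend scalars to an algebraic closure $\KK$ of $\CC(X)$. Let $x \in X(\KK)$ be the point given by the inclusion $\OOO(X) \subseteq \KK$. The subalgebra $\lieg_x$ of all elements whose image under $D$ vanishes at $x$ has finite codimension. By Proposition~\ref{codim.prop} it contains some $\lieg(F, N)$, where we may assume that $F \neq \emptyset$. Let $r := |F|$, let $Y \subseteq (\JJJ_N)^r$ be as in Lemma~\ref{jet.lem}, and choose $y \in Y$ with base points $F$.

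	Each elementary field $p\partial_i$ defines an action of the additive group on $Y \times X$, by $(\e_i(tp), 0)$ on $Y$ and by $\exp(t D_i(p))$ on $X$. Let $\HHH$ be the group generated by these actions. By \cite[Propositions 1.3, 1.5 and 1.8]{AFKKZ}, the orbits of such a group are locally closed and irreducible, and their tangent spaces are spanned by the $\HHH$-conjugates of the generating fields. These conjugates lie in the image of $\lieg$, because conjugation by $\exp(\xi)$ is given by $\exp(\pm\operatorname{ad} \xi)$ for a locally nilpotent derivation $\xi$. Conversely, $\lieg$ is tangent to the orbits, since the elementary fields generate it. So the tangent spaces of the orbits are exactly the images of $\lieg$.

	The same holds on $Y$. By Lemma~\ref{jet.lem}, all orbits in $Y$ are open, and so $\HHH$ is transitive on $Y$. Let $O$ be the orbit of $(y, x)$. The inclusion $\lieg(F, N) \subseteq \lieg_x$ says that the projection $O \to Y$ is \'etale at $(y, x)$. It is therefore finite and \'etale over a dense open set, and by homogeneity over all of $Y$. Since $Y$ is simply connected, $O$ is the graph of a morphism
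	\[
		\varphi \colon Y \to X \, , \qquad \varphi(y) = x \, ,
	\]
	which is equivariant for $\HHH$ and for $\lieg$. As $X$ is affine, $\varphi$ extends to $(\JJJ_N)^r$.

	\emph{Step 3: integration.} We return to the field $\CC$. The morphism $\varphi$ gives a $\lieg$-equivariant homomorphism $\OOO(X) \to \OOO((\JJJ_N)^r) \otimes_\CC \KK$. It is injective, since evaluation at $y$ recovers the inclusion $\OOO(X) \subseteq \KK$. Its image has coefficients in a finitely generated subalgebra $B \subseteq \KK$. With $Z := \Spec B$, we may thus regard $\OOO(X)$ as a $\lieg$-stable subalgebra of $\OOO((\JJJ_N)^r \times Z)$.

	We claim that this subalgebra is $\tG_n$-stable. Let $\gamma \colon \AA^1 \to \tG_n$ be a morphism with $\gamma(0) = (\id, 0)$, and put $\xi_t := \gamma'(t) \gamma(t)^{-1} \in \lieg[t]$. For $f_t \in \OOO(X)[t]$ we have
	\[
		\partial_t ( \gamma(t)^\ast f_t ) = \gamma(t)^\ast ( \xi_t f_t + \partial_t f_t )
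		\qquad \textrm{and} \qquad \xi_t f_t + \partial_t f_t \in \OOO(X)[t] \, .
	\]
	So for $f \in \OOO(X)$, all derivatives of $\gamma(t)^\ast f$ at $t = 0$ lie in $\OOO(X)$. As $\gamma(t)^\ast f$ is a polynomial in $t$, it lies in $\OOO(X)[t]$. These curves cover $\tG_n$, and the claim follows.

	We obtain an algebraic action $\Theta$ of $\tG_n$ on $X$ which satisfies (c) and induces $D$. In particular $\Theta(s(\e_i(p)))^\ast = \exp D_i(p)$. Hence the subgroup $\Gamma' \subseteq \Gamma$ on which $\theta$ and $\Theta \circ s$ agree is full.

	\emph{Step 4: uniqueness.} Suppose that two algebraic actions of $\tG_n$ agree on the image under $s$ of a full subgroup. By Zariski density, they agree on the one-parameter groups $(\e_i(tp), 0)$ with $p$ rational. So they induce the same action of $\lieg$. A homomorphism from a connected ind-group is determined by its differential (see \cite{FK}), so the two actions are equal.

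	\emph{Step 5: the factor $\kappa$.} For $\g \in \Gamma$, put $\kappa(\g) := \Theta(s(\g))^{-1} \theta(\g)$. This element commutes with $\Theta(s(\h))$ for all $\h \in \Gamma' \cap \g^{-1} \Gamma' \g$, and this group is full by Lemma~\ref{full.lem}. By Step 4, $\Theta$ equals its conjugate by $\kappa(\g)$. It follows that $\kappa$ is a homomorphism. Its kernel is $\Gamma'$, and (a) is proved.

	If $\Gamma = \EEE_n(\QQ)$, then $\Gamma'$ is normal in $\EEE_n(\QQ)$ and contains a non-trivial translation along each axis. Since difference operators are surjective on polynomials over $\QQ$, every rational elementary automorphism is a commutator with one of these translations. Thus $\Gamma' = \Gamma$. Together with Lemma~\ref{split.lem}, this proves (b).
\end{proof}

\subsection{Proof of the Application}

\begin{proof}[Proof of \textup{(a)}]
	The assumption means that $\Theta$ is non-trivial. We take up Step 2 of the previous proof, over $\KK$. By (I), we have
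	\[
		\lieg(F, N) + \lieg(F', N) = \lieg(F \cap F', N) \, .
	\]
	So for each $x' \in X(\KK)$ there is a smallest finite set $F(x')$ such that $\lieg_{x'}$ contains $\lieg(F(x'), N)$ for some $N$. The map $x' \mapsto F(x')$ is $\HHH$-equivariant. For the generic point $x$ we have $F(x) \neq \emptyset$, and we carry out the construction with $F = F(x)$. By transitivity, $F(\varphi(y'))$ is then the set of base points of $y'$, for every $y' \in Y$.

	Thus $\varphi(y')$ determines the base points of $y'$ up to order, and so $rn \leq \dim X < 2n$. It follows that $r = 1$, and that the closure $X_0$ of $\varphi(\JJJ_N^0)$ has dimension at most $\dim X - n < n$. Every proper closed subgroup of $\SL_n$ of codimension less than $n$ is parabolic. Hence $\SL_n$ acts trivially on the affine variety $X_0$.

	The subalgebra $\lieg^0 := \{ \, (\xi, \omega) \ | \ \xi(0) = 0 \, \}$ is tangent to $\JJJ_N^0$, and so it acts on $X_0$. No non-zero divergence-free field or closed $2$-form is $\SL_n$-invariant, so $\lieg^0 = [\liesl_n, \lieg^0]$ acts trivially on $X_0$. But $\lieg^0$ spans the tangent spaces of $\JJJ_N^0$. Therefore $\varphi$ is constant on $\JJJ_N^0$. Using translations, we see that $\varphi$ factors through the base point map $\JJJ_N \to \AA^n$.

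	So $\OOO(X)$ is a subalgebra of $B[\mathbf x] := B[x_1, \ldots, x_n]$ that is stable under all divergence-free fields. Put $B_0 := \OOO(X) \cap B$. Then $I := \{ \, b \in B \ | \ b x_1 \in \OOO(X) \, \}$ is an ideal of $B_0$. Every complex polynomial is of the form $\xi(x_1)$ with $\xi$ divergence-free, so $I[\mathbf x] \subseteq \OOO(X)$. Conversely, let $f \in \OOO(X)$ have degree $k \geq 1$. Applying $k-1$ partial derivatives and then fields $x_j \partial_i$ with $j \neq i$, we find that its coefficients of degree $k$ lie in $I$. By induction on $k$,
	\[
		\OOO(X) = B_0 + I[\mathbf x] \, .
	\]
	Setting $\mathbf x = 0$ shows that the domain $B_0$ is finitely generated. Modulo $I^2[\mathbf x]$, the elements of a finitely generated subalgebra of $B_0 + I[\mathbf x]$ have bounded degree. Hence $I = I^2$. As $\Theta$ is non-trivial, $I \neq 0$, and so $I = B_0$.

	Thus $X = \AA^n \times \Spec B_0$, and $\Theta \circ s$ is the standard action on the first factor. An automorphism that commutes with this action preserves the fixed locus $\{0\} \times \Spec B_0$ of $\SL_n$ and commutes with the translations. So it is of the form $\id \times \kappa'$, and this applies to every $\kappa(\g)$.
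\end{proof}

\begin{proof}[Proof of \textup{(b)}]
	Call the homomorphism $\theta$. As in Step 5 above, $\EEE_n(\CC)$ is the normal closure of the rational translations. So $\theta$ is non-trivial on $\EEE_n(\QQ)$. By the Main Theorem and part (a), we may conjugate $\theta$ so that it is the identity on $\EEE_n(\QQ)$.

	The centralizer in $\GGG_n$ of all rational $\e_1(q)$ is the group of all $\e_1(p)$. Hence $\theta(\e_1(p)) = \e_1(\theta_1(p))$ for an additive map $\theta_1$, which commutes with the rational translations and with $\SL_{n-1}(\QQ)$. The translations in $x_3, \ldots, x_n$ and the scaling $(x_2, x_3) \mapsto (2x_2, x_3/2)$ show that $\theta_1(a x_2^k) = \tau_k(a) x_2^k$ for $a \in \CC$. Taking $k$-th differences in $x_2$, we see that $\tau := \tau_k$ does not depend on $k$.

	Conjugation by $\SL_n(\QQ)$ gives $\theta(\e_2(a')) = \e_2(\tau(a'))$. The commutator of $\e_1(a x_2)$ and $\e_2(a')$ is $\e_1(\pm aa')$, so $\tau$ is a field embedding. Since $\SL_n(\QQ)$ and the $\e_1(a x_2^k)$ generate $\EEE_n(\CC)$, we conclude that $\theta(\f) = \tau(\f)$ for all $\f$.
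\end{proof}

\end{document}
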